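\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{subsubsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\aj}{aj}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mc}{\mathcal M^{\mathrm{ct}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\Yb}{\overline Y}

\title{Density of covers of elliptic curves in positive characteristic}
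\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the curves covering a given ordinary elliptic curve over $\overline{\mathbb F}_p$ are Zariski dense in every component of every stratum of positive $p$-rank in $\M_g$. For $p$ odd we prove the same for the hyperelliptic locus, where the stratum of $p$-rank one has exactly the dimension at which such intersections become likely. The first statement is a case of a characteristic $p$ analogue of the density theorem of Colombo--Pirola, which we establish, with the optimal bound on the codimension, for subvarieties of $\M_g$ that meet the boundary properly.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $g\ge2$. The curves of genus $g$ with a non-constant map to some elliptic curve form a countable union of subvarieties of $\M_g$, of expected codimension $g-1$. If the elliptic curve is prescribed, the expected codimension is $g$. Colombo and Pirola \cite{CP} asked in which subvarieties $Y\subset\M_g$ such curves are dense. Over $\mathbb C$ they proved density whenever $Y$ has codimension at most $g-1$, and Izadi \cite{Iz} extended this to codimension $g$. These theorems now belong to a general theory of likely intersections in characteristic zero (\cite{ES}, \cite{KU}).

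In characteristic $p$ the answer is different. Izadi \cite[\S 2]{Iz} observed that her theorem, which also applies to $\mathcal A_g$, fails on the locus of abelian varieties of $p$-rank zero. On the positive side, Chai--Oort \cite[Proposition 7.3]{CO} treated curves in a product of two modular curves, Maulik--Shankar--Tang \cite{MST} treated one-parameter families of abelian surfaces, and Asvin G.--He--Shankar \cite{GHS} treated pairs of curves on certain Hilbert modular surfaces. In all three works one intersects a curve with a sequence of divisors, and a general conjecture on such \emph{just-likely intersections} is recorded in \cite[Conjecture 1]{GHS}. Urbanik--Yang \cite{UY} have recently studied the codimension and the density of loci of split Jacobians in $\M_g$ itself.

The purpose of this article is to answer the question of Colombo--Pirola for the $p$-rank strata of positive $p$-rank, in every genus, and for a larger class of subvarieties that contains them. Here the special loci have large codimension, and $Y$ may be far from ordinary. We know of no earlier density result for the non-ordinary strata of $\M_g$ when $g\ge4$.

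\subsection{The main results}
Let $p$ be a prime and $k=\overline{\mathbb F}_p$. All moduli spaces are taken over $k$. For a subvariety $Y\subset\M_g$ and an elliptic curve $E/k$, put
$$Y_E=\{[C]\in Y(k): \text{there is a non-constant morphism } C\to E\}.$$
Write $\Yb$ for the closure of $Y$ in $\Mb_g$. We say that $Y$ \emph{meets the boundary properly} if, for each $\delta$, the curves with $\delta$ nodes form a subset of codimension at least $\delta$ in $\Yb$. This subset is allowed to be empty.

\begin{thmA}[Theorem \ref{thm:main}, Lemma \ref{lem:proper}]
Let $Y\subset\M_g$ be an irreducible subvariety of codimension at most $g-1$ which meets the boundary properly. Then $Y_E$ is Zariski dense in $Y$ for every ordinary elliptic curve $E/k$.
\end{thmA}

Let $\M_g^f\subset\M_g$ be the locus of curves of $p$-rank at most $f$. For $p$ odd, let $\HH_g^f$ be its intersection with the hyperelliptic locus.

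\begin{thmB}
Let $1\le f\le g$ and let $E/k$ be an ordinary elliptic curve.
\begin{enumerate}
\item (Corollary \ref{cor:strata}) $Y_E$ is Zariski dense in $Y$ for every irreducible component $Y$ of $\M_g^f$.
\item (Theorem \ref{thm:hyp}) If $p$ is odd, $Y_E$ is Zariski dense in $Y$ for every irreducible component $Y$ of $\HH_g^f$.
\end{enumerate}
\end{thmB}

Since $\dim\HH_g^1=g$, the case $f=1$ of Theorem B (2) is a just-likely intersection theorem in codimension $g$, for every $g$.

\begin{rem}
The components of $\M_g^0$ have codimension $g$, meet the boundary properly, and contain no cover of an ordinary elliptic curve. So the bound $g-1$ in Theorem A and the bound $f\ge1$ in Theorem B are optimal. The assumption on $E$ is needed already for $Y=\M_g$, because a cover of a supersingular elliptic curve is not ordinary.
\end{rem}

\begin{rem}
The theorem of Colombo--Pirola has no hypothesis at the boundary, and we have not been able to remove ours. The proof uses it at a single boundary component of $\Yb$ (Definition \ref{def:regular}). Theorem B is unconditional.
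\end{rem}

\subsection{Novelty of the method}
The complex proofs show that a real analytic period map is open, and then use the density of the rational points in a real Grassmannian. Neither step is available over $k$. The proofs in \cite{CO}, \cite{MST} and \cite{GHS} compare a global intersection number with local multiplicities, which is hard to do when the intersections may have excess dimension.

We estimate no multiplicities and use no tangent spaces, so inseparability plays no role. The covers are produced near the most degenerate curves in $\Yb$. The normalizations of those curves form a \emph{complete} family of compact type. On such a family the openness of the period map can be replaced by the positivity of one intersection number. This numerical notion of non-degeneracy is modelled on the Betti rank of Andr\'e--Corvaja--Zannier \cite{ACZ} and on its intersection-theoretic form in Yuan--Zhang \cite{YZ}. The link between completeness and the variation of an elliptic factor goes back to \cite{CP}, where it is used in the opposite direction (see also \cite{GMST}).

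\subsection{Strategy of the proofs}
Let $r$ be the largest toric rank of a curve in $\Yb$, and put $h=g-r$. Normalizing $r$ nodes gives curves of compact type of genus $h$ with points $P_1,Q_1,\dots,P_r,Q_r$. Consider a class $\sum a_j(P_j-Q_j)$ in their Jacobians. It is torsion at every $k$-point. Suppose that its torsion loci have the expected codimension $h$. Then a dimension count deforms them into the interior of $Y$, and after imposing $r-1$ more conditions on the periods we obtain a Jacobian with a Tate curve as a quotient. The $j$-invariant of a Tate curve is not constant, so it can be specialized into the isogeny class of $E$. This is Proposition \ref{prop:criterion}.

It remains to choose the $a_j$. For Theorem A we show that each dimension which a complete family lacks, compared with the maximum $2h-3$, is made up for by one more freely moving point (Proposition \ref{prop:points}). The induction is a refinement of the one behind Diaz's bound for complete families of compact type \cite{Di2}. For hyperelliptic curves we identify the relevant line bundle with a sum of cotangent classes and apply a theorem of Keel (Proposition \ref{prop:hyp}).

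\subsection{Organization of the paper}
In \S\ref{sec:review} we collect the facts that we need on stable curves and their Jacobians. In \S\ref{sec:rank} we define the rank of a section of an abelian scheme and bound its torsion loci. In \S\ref{sec:criterion} we prove the density criterion. In \S\ref{sec:complete} we compute ranks on complete families of curves, and in \S\ref{sec:proofs} we deduce Theorems A and B.

\section{Stable curves and their Jacobians}\label{sec:review}

\subsection{Conventions}
A \emph{subvariety} of a moduli stack is an integral closed substack. It is \emph{complete} if it is proper over $k$. A complete subvariety has a finite cover by a projective variety, on which we compute intersection numbers. We pass to such covers without comment.

The \emph{toric rank} of a stable curve is the first Betti number of its dual graph. The curves of toric rank zero are those of \emph{compact type}. They form the open substack $\Mc_{h,n}\subset\Mb_{h,n}$, over which the Jacobian is a principally polarized abelian scheme.

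\subsection{Abel--Jacobi sections}\label{sec:aj}
Let $a\in\ZZ^n$ have sum zero. The class of $\sum a_iP_i$ extends to a section $\aj_a$ of the Jacobian over $\Mc_{h,n}$. We also write it as $[\sum a_iP_i]$. It is compatible with forgetting a point of weight zero. Suppose that $C$ is obtained by gluing $\sigma_1\in C_1$ to $\sigma_2\in C_2$. Then the component of $\aj_a$ in the Jacobian of $C_l$ is
$$\Big[\sum_{P_i\in C_l}a_i(P_i-\sigma_l)\Big],\qquad l=1,2.$$

For a principally polarized abelian scheme $(B,\lambda)$ with Poincar\'e bundle $\mathcal P$, put $\mathcal L=(1,\lambda)^*\mathcal P$. This bundle is symmetric, rigidified and relatively ample. Hain's formula (\cite{Ha}, see also \cite{GZ}) gives
\begin{equation}\label{eq:hain}
[P_1-P_2]^*\mathcal L=\psi_1+\psi_2-\Delta_{1|2}\quad\text{in }\operatorname{Pic}(\Mc_{h,2})_{\mathbb Q},
\end{equation}
where $\Delta_{1|2}$ is the divisor of curves with a node separating $P_1$ from $P_2$. The formula is proved over $\mathbb C$. It holds over $k$ because both sides are defined over $\ZZ$, and $\Mc_{h,2}$ is smooth over $\ZZ$ with geometrically irreducible fibres.

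\subsection{Two positivity results}
\begin{thm}[Diaz \cite{Di1}; Looijenga \cite{Lo} in characteristic $p$]\label{thm:diaz}
For $h\ge2$, a complete subvariety of $\M_h$ has dimension at most $h-2$.
\end{thm}

\begin{thm}[Keel {\cite[Theorem 0.4 and \S 4]{Ke}}]\label{thm:keel}
For $h\ge2$, the class $\psi_1$ on $\Mb_{h,1}$ is nef, and it is big on every subvariety that meets $\M_{h,1}$.
\end{thm}

We also use that each $\psi_i$ is nef on $\Mb_{h,n}$ (loc.\ cit.).

\subsection{The $p$-rank strata}\label{sec:prank}
For $0\le f\le g$ the locus $\M_g^f$ has pure codimension $g-f$ in $\M_g$ (Faber--van der Geer \cite[Theorem 2.3]{FG}). For $p$ odd, $\HH_g^f$ has pure codimension $g-f$ in the hyperelliptic locus, hence pure dimension $g-1+f$ (Glass--Pries \cite[Theorem 1]{GP}). The corresponding statements in genus one are classical.

The $p$-rank of a stable curve is its toric rank plus the $p$-ranks of its normalized components. Apply the results above to these components. We find that in each boundary stratum of $\Mb_g$, the curves of $p$-rank at most $f$ form a locus which is empty or of codimension $g-f$. The same holds in each stratum of $\Mb_{0,2g+2}$, regarded as a parameter space of admissible double covers.

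\subsection{Uniformization}\label{sec:unif}
Let $C/k$ be a stable curve of genus $g$ and toric rank $r$, and put $h=g-r$. We say that $C$ has \emph{disjoint cycles} if the first homology of its dual graph has a basis of circuits $\gamma_1,\dots,\gamma_r$, no two of which share an edge. An irreducible curve has this property. Assume that $C$ has disjoint cycles. Normalizing one node on each $\gamma_j$ gives a point
\begin{equation}\label{eq:normalize}
(C',P_1,Q_1,\dots,P_r,Q_r)\in\Mc_{h,2r}.
\end{equation}

Let $\RR$ be the universal deformation ring of $C$ over $k$. Let $t_e\in\RR$ be a smoothing parameter of the node $e$, and put $q_j=\prod_{e\in\gamma_j}t_e$. The theory of degenerations (\cite[Chapters II and III]{FC}, \cite{BL}) provides an extension
$$1\to\GG_m^r\to G\to B\to0$$
over $\RR$, together with periods $\omega_1,\dots,\omega_r\in G(\RR[1/q_1\cdots q_r])$. Here $B$ is a principally polarized abelian scheme of relative dimension $h$, and the extension is classified by sections $c_1,\dots,c_r$ of $B^\vee\cong B$. These data have the following properties.
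\begin{itemize}
\item[(U1)] We have $\omega_j=\epsilon_j(q_j)\,g_j$, where $\epsilon_j$ is the $j$-th cocharacter of $\GG_m^r$ and $g_j\in G(\RR)$.
\item[(U2)] Let $\RR\to O$ be a local homomorphism to a complete discrete valuation ring with fraction field $K$, such that the curve over $K$ is smooth. Then its Jacobian is the rigid analytic quotient of $G_K$ by the lattice generated by the $\omega_j$.
\item[(U3)] Over the locus where all $t_e$ vanish, $G$ is the generalized Jacobian and $B$ is the Jacobian of $C'$. With a suitable labelling of the branches, $c_j=[P_j-Q_j]$ there.
\end{itemize}
Property (U1) is the Picard--Lefschetz formula (\cite[III.8]{FC}). The monodromy pairing along $t_e=0$ is $(\gamma,\gamma')\mapsto\gamma(e)\gamma'(e)$, and this is diagonal in the basis $\gamma_j$ because the circuits share no edge.

\section{The rank of a section}\label{sec:rank}

\subsection{Definition and first properties}
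Let $S$ be a projective variety of dimension $d$ with an ample class $H$. Let $B\to S$ be a principally polarized abelian scheme of relative dimension $h$. For a section $c$ put $\theta_c=c^*\mathcal L$.

The class $\theta_c$ is nef. Indeed, $\mathcal L+NH$ is nef on $B$ for some $N$. Pulling back by $[n]$ shows that $n^2\mathcal L+NH$ is nef for every $n$.

\begin{defn}
The \emph{rank} $\rk(c)$ is the numerical dimension of $\theta_c$, that is, the largest $\nu\le d$ with $\theta_c^\nu\cdot H^{d-\nu}>0$. On a reducible projective scheme we take the maximum over the irreducible components.
\end{defn}

If $B=B_0\times S$ is constant, then $\rk(c)$ is the dimension of the image of $c:S\to B_0$. Multiplying $c$ by a non-zero integer does not change its rank. By the usual properties of the numerical dimension of a nef class, the rank does not increase under pull-back, and it is preserved by pull-back along a surjection.

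\begin{lem}\label{lem:torsion}
There is a dense open subset $S^\circ\subset S$ such that
$$\dim\big(S^\circ\cap\{nc=0\}\big)\le d-\rk(c)\qquad\text{for all }n\ge1.$$
Moreover $\rk(c)\le h$.
\end{lem}

\begin{proof}
Put $\nu=\rk(c)$ and take $H$ very ample. Choose $d-\nu+1$ general sections of $H$. Let $S'$ be the closure of the graph of the rational map they define, with projection $\pi:S'\to\PP^{d-\nu}$. Put $L=\theta_c+\pi^*\oo(1)$. This is a sum of nef classes, and
$$L^d\ge\theta_c^\nu\cdot\pi^*\oo(1)^{d-\nu}=\theta_c^\nu\cdot H^{d-\nu}>0.$$
So $L$ is big, and a multiple of $L$ is the sum of an ample divisor and an effective divisor $F$. On a curve contained in $\{nc=0\}$ the class $n^2\theta_c=\theta_{nc}$ vanishes. If $\pi$ also contracts this curve, it has $L$-degree zero and therefore lies in $F$. Thus $\pi$ is quasi-finite on $\{nc=0\}\setminus F$, for every $n$. This gives the first assertion.

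Let $x\in S^\circ(k)$. Since $k=\overline{\mathbb F}_p$, the point $c(x)$ has finite order $n$. Near $x$ the locus $\{nc=0\}$ is defined by $h$ equations. Hence $d-h\le d-\nu$.
\end{proof}

\subsection{Sections of maximal rank}
\begin{lem}\label{lem:generic}
Let $c_1,\dots,c_r$ be sections. Suppose that $\sum a_jc_j$ has rank $h$ for one $a\in\ZZ^r$. Then it has rank $h$ for all $a\in\ZZ^r$ outside the zero set of a non-zero polynomial.
\end{lem}

\begin{proof}
By the theorem of the cube, the class $\theta_{\sum a_jc_j}$ is a quadratic function of $a$. So $\theta_{\sum a_jc_j}^h\cdot H^{d-h}$ is a polynomial in $a$.
\end{proof}

\begin{lem}\label{lem:fibration}
Let $\pi:S\to S_1$ be a surjection of projective varieties which is flat over $s\in S_1(k)$. Let $B=\pi^*B_1\times B_2$ with the product polarization, and let $c=(\pi^*c_1,c_2)$. Then
$$\rk(c)\ge\rk(c_1)+\rk(c_2|_{S_s}).$$
\end{lem}

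\begin{proof}
Call the two ranks on the right $\nu_1$ and $\nu_2$. Let $d_1=\dim S_1$ and let $H_1$ be ample on $S_1$. The class $\theta_{c_1}^{\nu_1}H_1^{d_1-\nu_1}$ has positive degree, so its pull-back is numerically a positive multiple of $[S_s]$. Hence
$$\pi^*\big(\theta_{c_1}^{\nu_1}H_1^{d_1-\nu_1}\big)\cdot\theta_{c_2}^{\nu_2}\cdot H^{d-d_1-\nu_2}>0.$$
We may assume that $H-\pi^*H_1$ is nef. We have $\theta_c=\pi^*\theta_{c_1}+\theta_{c_2}$, and all these classes are nef. It follows that $\theta_c^{\nu_1+\nu_2}\cdot H^{d-\nu_1-\nu_2}>0$.
\end{proof}

\section{The density criterion}\label{sec:criterion}

\subsection{The most degenerate boundary components}\label{sec:setup}
Let $Y\subset\M_g$ be a subvariety of dimension $d$. Let $r=r(Y)$ be the largest toric rank of a curve in $\Yb$, and put $h=g-r$. Assume that $r\ge1$. Let $D$ be an irreducible component of the locus of toric rank $r$ in $\Yb$, and assume that its general member has disjoint cycles.

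The construction \eqref{eq:normalize} gives a subvariety $\widetilde D\subset\Mb_{h,2r}$ which the gluing map sends finitely onto $D$. Gluing raises the toric rank by $r$. By the maximality of $r$, every member of $\widetilde D$ is therefore of compact type. So $\widetilde D$ is a complete subvariety of $\Mc_{h,2r}$. It carries the sections $c_j=[P_j-Q_j]$.

\begin{prop}\label{prop:criterion}
Assume that $D$ has codimension $r$ in $\Yb$, and that $\sum a_jc_j$ has rank $h$ on $\widetilde D$ for some $a\in\ZZ^r$. Then $Y_E$ is Zariski dense in $Y$ for every ordinary elliptic curve $E/k$.
\end{prop}

The rest of this section is the proof. By Lemma \ref{lem:generic} we may assume that all $a_j>0$. Put $c=\sum a_jc_j$. Let $Y_1\subsetneq\Yb$ be a closed subset containing $\Yb\setminus Y$. We must find a point of $Y_E$ outside $Y_1$.

\subsection{Deforming a torsion locus into the interior}
Take an affine \'etale chart of $\Mb_g$ at a general point of $D$, on which the nodes and their branches are labelled and the functions $t_e$ are defined. Let $\Spec A$ be the preimage of $\Yb$ in this chart. It is reduced of pure dimension $d$. Put $I=(q_1,\dots,q_r)\subset A$. The zero set of $I$ is the locus of toric rank $r$. After shrinking the chart, we may thus assume that $\mathfrak p=\sqrt I$ is a prime ideal of height $r$, and that the dual graph is constant on $V(\mathfrak p)$. By Lemma \ref{lem:torsion} we may also assume that
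\begin{equation}\label{eq:leaf}
\dim\big(V(\mathfrak p)\cap\{nc=0\}\big)\le d-r-h\qquad\text{for all }n\ge1.
\end{equation}

Choose a non-zero-divisor $\varphi\in A$ which vanishes on the preimage of $Y_1$. The ring $A_{\mathfrak p}/(\varphi)$ has dimension less than $r$. So does its associated graded ring for the $I$-adic filtration. Hence there is a form $\Phi\in A_{\mathfrak p}[X_1,\dots,X_r]$ of some degree $N$, with a unit among its coefficients, such that
\begin{equation}\label{eq:relation}
\Phi(q_1,\dots,q_r)\in(\varphi)+\mathfrak p I^N.
\end{equation}
Shrinking once more, we may assume that all of this holds over $A$.

Fix a closed point $x\in V(\mathfrak p)$ and let $R$ be the completed local ring of $A$ at $x$. It is a quotient of the universal deformation ring of the curve at $x$, so the data of \S\ref{sec:unif} are defined over $R$. By (U3), the section $\sum a_jc_j$ of $B$ over $R$ extends $c$, and we denote it by the same letter. Let $n$ be the order of $c(x)$. Let $\Spec R'$ be an irreducible component of $\{nc=0\}\subset\Spec R$, with its reduced structure.

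\begin{lem}\label{lem:sop}
The elements $q_1,\dots,q_r$ are part of a system of parameters of $R'$, and $\varphi\ne0$ in $R'$.
\end{lem}

\begin{proof}
The locus $\{nc=0\}$ is defined by $h$ equations, so $\dim R'\ge d-h$. By \eqref{eq:leaf} we have $\dim R'/IR'\le d-h-r$. Since $I$ has $r$ generators, both inequalities are equalities. This proves the first assertion.

Suppose that $\varphi=0$ in $R'$. Then \eqref{eq:relation} gives $\Phi(q_1,\dots,q_r)\in\mathfrak m_{R'}I^N$. As $\Phi$ has a unit coefficient, this contradicts the analytic independence of a system of parameters (\cite[Theorem 14.5]{Ma}).
\end{proof}

\subsection{A Tate curve as a quotient}
\begin{lem}\label{lem:tate}
There are a field $K\supset k$ and a point of $(Y\setminus Y_1)(K)$ whose Jacobian maps onto an elliptic curve with $j$-invariant not in $k$.
\end{lem}

\begin{proof}
Consider the character $z\mapsto\prod z_j^{na_j}$ of $\GG_m^r$. The push-out of $G$ along it is classified by $nc$, which vanishes over $R'$. So the character extends to a homomorphism $\chi:G_{R'}\to\GG_m$. Put $b=a_1\cdots a_r$ and
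$$u_j=\chi(\omega_j)^{b/a_j}.$$
By (U1), $u_j$ is a unit of $R'$ times $q_j^{nb}$. By Lemma \ref{lem:sop} we can complete the $u_j$ to a system of parameters $u_1,\dots,u_r,s_1,\dots,s_l$. Then $R'$ is finite over the power series ring
$$P=k[[u_1,\dots,u_r,s_1,\dots,s_l]]\subset R'.$$

Since $R'$ is a domain and $\varphi\ne0$, the ideal $\varphi R'\cap P$ contains a non-zero element $\varphi_0$. Since $k$ is infinite, there are $\zeta_2,\dots,\zeta_r\in k^\times$ such that $\varphi_0$ does not lie in the prime ideal
$$(u_2-\zeta_2u_1,\dots,u_r-\zeta_ru_1)\subset P.$$
Let $\mathfrak q$ be a prime of $R'$ lying over this ideal. It contains neither $\varphi$ nor $u_1$. Choose a complete discrete valuation ring $O$ dominating $R'/\mathfrak q$, and let $K$ be its fraction field. As $\varphi\ne0$ in $K$, we obtain a $K$-point of $Y\setminus Y_1$. Let $J$ be its Jacobian.

The $\zeta_j$ are roots of unity, say of order dividing $m$. Put $Q=u_1^m\in K$, so that $0<|Q|<1$. In $K$ we have
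$$\chi(\omega_j)^{bm}=u_j^{a_jm}=Q^{a_j}\qquad(1\le j\le r).$$
By (U2), the character $\chi^{bm}$ induces a surjective homomorphism from $J^{\mathrm{an}}$ onto the Tate curve $\GG_m^{\mathrm{an}}/Q^\ZZ$. This homomorphism is algebraic by rigid GAGA. The $j$-invariant of the Tate curve has absolute value $|Q|^{-1}>1$, so it is not in $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
The point, the elliptic curve and the surjection of Lemma \ref{lem:tate} are defined over a finitely generated $k$-subalgebra of $K$. So there are a variety $Z/k$, a morphism $Z\to Y\setminus Y_1$, and an elliptic curve $\mathcal E/Z$ with non-constant $j$-invariant, such that the Jacobian of each curve $C_z$ maps onto $\mathcal E_z$.

The set $j(Z(k))$ has finite complement in $k$. The isogeny class of the ordinary curve $E$ is infinite, since its members have infinitely many different orders as endomorphism rings. Hence $\mathcal E_z$ is isogenous to $E$ for some $z\in Z(k)$. The curve $C_z$ generates its Jacobian, so it has a non-constant map to $E$. Thus $[C_z]\in Y_E\setminus Y_1$.
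\end{proof}

\section{Complete families of curves of compact type}\label{sec:complete}

\subsection{Adding marked points}
For a complete subvariety $W\subset\Mc_{h,n}$, let $W[m]$ be its preimage in $\Mc_{h,n+m}$. It is proper and flat over $W$. It is irreducible if the general member of $W$ is smooth.

\begin{defn}
We say that $m$ \emph{points suffice for} $W$ if $\aj_a$ has rank $h$ on $W[m]$ for some $a\in\ZZ^{n+m}$ of sum zero.
\end{defn}

If $m$ points suffice for $W$, then so does any larger number. They also suffice for every complete subvariety containing $W$.

\begin{prop}\label{prop:points}
\begin{enumerate}
\item Let $h\ge1$ and let $W\subset\Mc_{h,1}$ be complete. Then $m=2h-1-\dim W$ is at least $1$, and $m$ points suffice for $W$.
\item Let $h\ge2$ and let $T\subset\Mc_h$ be complete, with all members singular. Then $m=2h-2-\dim T$ is at least $2$, and $m$ points suffice for $T$.
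\item Let $h\ge2$ and let $T\subset\Mc_h$ be complete. Then $m=2h-1-\dim T$ is at least $2$, and $m$ points suffice for $T$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $h$. If $h=1$, then $W$ is a point, and one moving point sweeps out the elliptic curve. Let $h\ge2$ and assume (1) in smaller genus.

\textbf{(2)} There are $h_1,h_2\ge1$ with sum $h$ and a complete subvariety $W\subset\Mc_{h_1,1}\times\Mc_{h_2,1}$ which the gluing map sends finitely onto $T$. Let $W_1$ be its image in the first factor. Put
$$m_1=2h_1-1-\dim W_1,\qquad m_2=2h_2-1-(\dim W-\dim W_1).$$
Then $m_1+m_2=m$. We apply (1) to $W_1$ and to the components of a general fibre of $W\to W_1$. In particular $m_1,m_2\ge1$.

Let $\sigma_1,\sigma_2$ denote the points that are glued. By (1) and Lemma \ref{lem:generic}, there are a component $S_1$ of $W_1[m_1]$ and a vector $a'\in\ZZ^{m_1}$ of non-zero sum such that $[\sum a_i'(P_i-\sigma_1)]$ has rank $h_1$ on $S_1$. By flatness $S_1$ maps onto $W_1$. Put
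$$S=S_1\times_{W_1}W\times_{\Mc_{h_2,1}}\Mc_{h_2,1+m_2}.$$
Choose a general point $s\in S_1(k)$. Every component of $S$ that meets the fibre $S_s$ then maps onto $S_1$ and is flat over $s$. The fibre $S_s$ is obtained by adding $m_2$ points to a general fibre of $W\to W_1$. By (1) and Lemma \ref{lem:generic} again, there is $a''\in\ZZ^{m_2}$ of non-zero sum such that $[\sum a_i''(P_i-\sigma_2)]$ has rank $h_2$ on $S_s$.

After multiplying $a'$ and $a''$ by non-zero integers, we may assume that $a=(a',a'')$ has sum zero. Gluing $\sigma_1$ to $\sigma_2$ defines a morphism $S\to T[m]$. By \S\ref{sec:aj}, the pull-back of $\aj_a$ is the pair formed by the two sections above. It has rank $h$ by Lemma \ref{lem:fibration}. Hence $\aj_a$ has rank $h$ on $T[m]$.

\textbf{(3)} Suppose that $T$ contains a singular curve. The singular curves form a divisor in $\Mc_h$, so $T$ contains a complete subvariety of singular curves of dimension at least $\dim T-1$. Now apply (2).

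Otherwise $T\subset\M_h$, and $m\ge h+1$ by Theorem \ref{thm:diaz}. Fix a curve $C$ in $T$. The classes $[P_1+\dots+P_h-hP_{h+1}]$ fill up its Jacobian, so $m$ points suffice.

\textbf{(1)} Let $T$ be the image of $W$ in $\Mc_h$. Suppose first that $\dim T=\dim W$, or that all members of $T$ are singular. By (3) or (2) respectively, $m\ge2$ and $m$ points suffice for $T$. Forgetting the marked point of $W$ gives a surjection $W[m]\to T[m]$. So $m$ points suffice for $W$, with weight zero at that point.

In the remaining case $\dim T=\dim W-1$ and the general member of $T$ is smooth. Then $W=T[1]$ and $W[m]=T[m+1]$. Since $m+1=2h-1-\dim T$, we conclude by (3).
\end{proof}

\subsection{Hyperelliptic families}
\begin{prop}\label{prop:hyp}
Let $h\ge1$ and let $S\subset\Mc_{h,2}$ be complete. Suppose that its general member is $(C,P,\iota P)$, where $C$ is smooth and $\iota$ is an involution with quotient $\PP^1$. Then $[P-\iota P]$ has rank $\dim S$. In particular $\dim S\le h$.
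\end{prop}

\begin{proof}
If $h=1$, then $j$ is constant on $S$, and $P-\iota P$ determines the pointed curve. So the assertion is clear. Let $h\ge2$.

We claim that $S$ does not meet $\Delta_{1|2}$. By the uniqueness of stable models, each member $(C,P_1,P_2)$ of $S$ has an involution which exchanges $P_1$ and $P_2$ and acts by $-1$ on the Jacobian. Such an involution preserves every component of positive genus. Suppose that $P_1$ and $P_2$ lie on different components, and consider the path joining them in the dual tree. Let $C_i$ be the subcurve containing $P_i$ which is cut off by the edge of the path nearest to $P_i$. The subcurves $C_1$ and $C_2$ have no common component, and the involution exchanges them. Each carries only one marked point, so by stability it has a component of positive genus. This is a contradiction, and the claim follows.

By \eqref{eq:hain}, the class $[P_1-P_2]^*\mathcal L$ equals $\psi_1+\psi_2$ on $S$. The map $S\to\Mb_{h,1}$ which forgets $P_2$ is generically finite onto its image, and this image meets $\M_{h,1}$. On $\Mb_{h,2}$, the class $\psi_1$ is the pull-back of $\psi_1$ from $\Mb_{h,1}$ plus a boundary divisor, which does not contain $S$. So $\psi_1$ is big on $S$ by Theorem \ref{thm:keel}. As $\psi_2$ is nef, the sum is big, and the rank is $\dim S$. The last assertion follows from Lemma \ref{lem:torsion}.
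\end{proof}

\section{The density theorems}\label{sec:proofs}

\subsection{Subvarieties of small codimension}
\begin{defn}\label{def:regular}
Let $Y\subset\M_g$ be a subvariety and let $r=r(Y)$. We say that $Y$ is \emph{boundary-regular} if the locus of irreducible curves with $r$ nodes in $\Yb$ has a component of codimension $r$.
\end{defn}

\begin{lem}\label{lem:proper}
If $Y$ meets the boundary properly, then it is boundary-regular.
\end{lem}

\begin{proof}
Take a curve of toric rank $r$ in $\Yb$, and choose $r$ of its nodes whose normalization is connected. Locally, the persistence of these nodes is expressed by $r$ equations. So $\Yb$ contains a subvariety of codimension at most $r$ along which they persist. By hypothesis this subvariety has codimension exactly $r$, and its general member has no other node. That member is therefore irreducible.
\end{proof}

\begin{thm}\label{thm:main}
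Let $Y\subset\M_g$ be a boundary-regular subvariety of codimension at most $g-1$. Then $Y_E$ is Zariski dense in $Y$ for every ordinary elliptic curve $E/k$.
\end{thm}

\begin{proof}
We have $\dim Y\ge2g-2$. A complete subvariety of $\Mc_g$ has dimension at most $2g-3$ by Proposition \ref{prop:points} (3). Hence $r=r(Y)\ge1$. Let $D$ be the closure of a component as in Definition \ref{def:regular}. Near an irreducible curve with $r$ nodes, the toric rank equals $r$ exactly where all the nodes persist. So $D$ is a component of the locus of toric rank $r$, and we are in the situation of \S\ref{sec:setup}. The general member of $\widetilde D\subset\Mc_{h,2r}$ is smooth, and
$$\dim\widetilde D=\dim Y-r\ge2h+r-2.$$
By Proposition \ref{prop:criterion} it is enough to find a combination of the $c_j$ of rank $h$. If $h=0$ there is nothing to prove.

Let $h=1$. The $j$-invariant is constant on $\widetilde D$. If all the differences $P_j-Q_j$ were constant, then $\widetilde D$ would have dimension at most $r-1$, because of translations. But $\dim\widetilde D\ge r$. So some $c_j$ has rank one.

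Let $h\ge2$. Let $T$ be the image of $\widetilde D$ in $\Mc_h$, and put $m=2h-1-\dim T\ge2$. The generic fibre of $\widetilde D\to T$ has dimension at least $r+m-1$. So at least $r+m-1$ of the $2r$ marked points are algebraically independent over the function field of $T$. These points include $m-1$ complete pairs, say $(P_j,Q_j)$ for $j<m$. Forgetting the other pairs gives a dominant morphism
$$\widetilde D\to T[2m-2],$$
which is surjective because $\widetilde D$ is complete.

Define a morphism $T[m]\to T[2m-2]$ as follows. Given $(C,P_1,\dots,P_{m-1},Q)$, attach at $Q$ a fixed rational curve carrying $Q_1,\dots,Q_{m-1}$. If $m=2$, take the identity instead. The section $[\sum_{j<m}a_j(P_j-Q_j)]$ pulls back to $[\sum_{j<m}a_j(P_j-Q)]$, and every Abel--Jacobi section on $T[m]$ has this form. By Proposition \ref{prop:points} (3), one of them has rank $h$. The corresponding section has rank $h$ on $T[2m-2]$, hence also on $\widetilde D$.
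\end{proof}

\begin{cor}\label{cor:strata}
Let $1\le f\le g$ and let $Y$ be a component of $\M_g^f$. Then $Y_E$ is Zariski dense in $Y$ for every ordinary elliptic curve $E/k$.
\end{cor}

\begin{proof}
By \S\ref{sec:prank}, $Y$ has codimension $g-f\le g-1$ and meets the boundary properly.
\end{proof}

\subsection{The hyperelliptic strata}
\begin{thm}\label{thm:hyp}
Let $p$ be odd, let $1\le f\le g$, and let $Y$ be a component of $\HH_g^f$. Then $Y_E$ is Zariski dense in $Y$ for every ordinary elliptic curve $E/k$.
\end{thm}

\begin{proof}
Let $r=r(Y)$. The toric rank is at most the $p$-rank, so $r\le f$. If $r=0$, then adding a pair of conjugate points would give a complete subvariety of $\Mc_{g,2}$ of dimension $g+f$. This contradicts Proposition \ref{prop:hyp}. So $1\le r\le f$.

Admissible double covers define a finite map from $\Mb_{0,2g+2}$ onto the coarse space of the closed hyperelliptic locus. Let $Y'\subset\Mb_{0,2g+2}$ be a subvariety that maps onto $\Yb$. An edge of the dual tree of a point of $\Mb_{0,2g+2}$ is called \emph{even} if it has an even number of marked points on each side. A vertex is called \emph{split} if it has no marked point and only even edges. The double cover has two nodes over each even edge and two components over each split vertex. So its toric rank is the number of even edges minus the number of split vertices.

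Take a point of $Y'$ of toric rank $r$. Contract the odd edges of its tree. Then contract, one at a time, edges that join a split vertex to a non-split vertex. These steps preserve the toric rank. Hence the point lies in the closure of a stratum $\Sigma$ whose tree has $r$ edges, all even, and no split vertex. We have
$$\overline\Sigma=\prod_\alpha\Mb_{0,2h_\alpha+2+n_\alpha},\qquad\sum_\alpha h_\alpha=g-r,\qquad\sum_\alpha n_\alpha=2r.$$
Here $\alpha$ runs over the $r+1$ vertices, $n_\alpha\ge1$ is the valence of $\alpha$, and $h_\alpha\ge0$ is the genus of the double cover $C_\alpha$ over $\alpha$.

Let $D'$ be a component of $Y'\cap\overline\Sigma$. It has dimension at least $\dim Y-r$. By \S\ref{sec:prank}, $Y'$ meets each stratum with $\delta$ edges in dimension at most $\dim Y-\delta$. Hence $D'$ meets $\Sigma$, and
\begin{equation}\label{eq:dimD}
\dim D'=\dim Y-r=g-1+f-r.
\end{equation}
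A point of toric rank $r$ has at least $r$ edges. So the same bound shows that the image $D$ of $D'$ is a component of the locus of toric rank $r$ in $\Yb$, of codimension $r$. Its general member has disjoint cycles, one over each edge of the tree.

Let $D_\alpha$ be the projection of $D'$ to the factor indexed by $\alpha$. By the maximality of $r$, the curves $C_\alpha$ remain of compact type over all of $D_\alpha$. If $h_\alpha\ge1$, keep only one of the $n_\alpha$ pairs of conjugate points on $C_\alpha$. This gives a complete subvariety $S_\alpha\subset\Mc_{h_\alpha,2}$, and Proposition \ref{prop:hyp} yields
$$\dim D_\alpha\le\dim S_\alpha+n_\alpha-1\le h_\alpha+n_\alpha-1.$$
If $h_\alpha=0$, the whole factor has dimension $n_\alpha-1$, so the outer inequality still holds. Summing over $\alpha$ gives
$$\dim D'\le\sum_\alpha\dim D_\alpha\le(g-r)+2r-(r+1)=g-1.$$
Compare this with \eqref{eq:dimD} and recall that $r\le f$. We find that all the inequalities are equalities. Thus $D'=\prod_\alpha D_\alpha$, and $\dim S_\alpha=h_\alpha$ whenever $h_\alpha\ge1$.

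Over a finite cover of $D'$, the Jacobian of the curve \eqref{eq:normalize} is the product of the Jacobians of the $C_\alpha$. By \S\ref{sec:aj}, the component of $\sum a_jc_j$ in the Jacobian of $C_\alpha$ is
$$\sum_{j}\pm a_j\,[P_{j,\alpha}-\iota P_{j,\alpha}],$$
where $j$ runs over the edges at $\alpha$, and $P_{j,\alpha}$, $\iota P_{j,\alpha}$ are the points of $C_\alpha$ over the edge $j$. By Proposition \ref{prop:hyp}, one of the sections in brackets has rank $h_\alpha$ on $D_\alpha$. By Lemma \ref{lem:generic} we can choose $a$ so that the sum has rank $h_\alpha$ on $D_\alpha$ for all $\alpha$ at once. By Lemma \ref{lem:fibration}, the section $\sum a_jc_j$ then has rank $\sum h_\alpha=g-r$. Proposition \ref{prop:criterion} finishes the proof.
\end{proof}

\begin{thebibliography}{GMST}

\bibitem[ACZ]{ACZ} Y.~Andr\'e, P.~Corvaja and U.~Zannier, \textsl{The Betti map associated to a section of an abelian scheme}, Invent. Math. \textbf{222} (2020), 161--202.

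\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \textsl{Degenerating abelian varieties}, Topology \textbf{30} (1991), 653--698.

\bibitem[CO]{CO} C.-L.~Chai and F.~Oort, \textsl{Hypersymmetric abelian varieties}, Pure Appl. Math. Q. \textbf{2} (2006), 1--27.

\bibitem[CP]{CP} E.~Colombo and G.~P.~Pirola, \textsl{Some density results for curves with non-simple Jacobians}, Math. Ann. \textbf{288} (1990), 161--178.

\bibitem[Di1]{Di1} S.~Diaz, \textsl{A bound on the dimensions of complete subvarieties of $\mathcal M_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

\bibitem[Di2]{Di2} S.~Diaz, \textsl{Complete subvarieties of the moduli space of smooth curves}, in Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 77--81.

\bibitem[ES]{ES} S.~Eterovi\'c and T.~Scanlon, \textsl{Likely intersections}, arXiv:2211.10592.

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \textsl{Degeneration of Abelian Varieties}, Springer, 1990.

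\bibitem[FG]{FG} C.~Faber and G.~van der Geer, \textsl{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. \textbf{573} (2004), 117--137.

\bibitem[GHS]{GHS} Asvin G., Q.~He and A.~N.~Shankar, \textsl{Just-likely intersections on Hilbert modular surfaces}, arXiv:2209.02806.

\bibitem[GMST]{GMST} S.~Grushevsky, G.~Mondello, R.~Salvati Manni and J.~Tsimerman, \textsl{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem[GP]{GP} D.~Glass and R.~Pries, \textsl{Hyperelliptic curves with prescribed $p$-torsion}, Manuscripta Math. \textbf{117} (2005), 299--317.

\bibitem[GZ]{GZ} S.~Grushevsky and D.~Zakharov, \textsl{The double ramification cycle and the theta divisor}, Proc. Amer. Math. Soc. \textbf{142} (2014), 4053--4064.

\bibitem[Ha]{Ha} R.~Hain, \textsl{Normal functions and the geometry of moduli spaces of curves}, in Handbook of Moduli, Vol.~I, International Press, 2013, 527--578.

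\bibitem[Iz]{Iz} E.~Izadi, \textsl{Density and completeness of subvarieties of moduli spaces of curves or abelian varieties}, Math. Ann. \textbf{310} (1998), 221--233.

\bibitem[Ke]{Ke} S.~Keel, \textsl{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. (2) \textbf{149} (1999), 253--286.

\bibitem[KU]{KU} N.~Khelifa and D.~Urbanik, \textsl{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[Lo]{Lo} E.~Looijenga, \textsl{On the tautological ring of $\mathcal M_g$}, Invent. Math. \textbf{121} (1995), 411--419.

\bibitem[Ma]{Ma} H.~Matsumura, \textsl{Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem[MST]{MST} D.~Maulik, A.~N.~Shankar and Y.~Tang, \textsl{Reductions of abelian surfaces over global function fields}, Compos. Math. \textbf{158} (2022), 893--950.

\bibitem[UY]{UY} D.~Urbanik and Z.~Yang, \textsl{Special loci in the moduli of curves}, arXiv:2610.08382.

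\bibitem[YZ]{YZ} X.~Yuan and S.-W.~Zhang, \textsl{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\end{thebibliography}

\end{document}
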